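# Finding a Second Hamiltonian Cycle in Odd-Degree Graphs Is PPA-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the search problem behind the theorem of Smith and Thomason: given a Hamiltonian cycle in a graph whose degrees are all odd, find another one. Papadimitriou placed this problem in PPA when he introduced the class in 1994, and left its completeness open. We show that it is PPA-complete, even if every degree is 3 or 5. In the reduction, the free end of a Hamiltonian path travels along prescribed tracks and is steered by edges that record a truth assignment. The restriction to cubic graphs remains open, and we show that the obvious local replacement cannot settle it.

## 1 Introduction

Parity arguments often guarantee that an object exists without giving an efficient way to find it. The classic example is Smith's theorem that every edge of a cubic graph lies on an even number of Hamiltonian cycles [15]. Thomason [13] extended it to all graphs with only odd degrees. Such a graph never has exactly one Hamiltonian cycle, so the following problem of Papadimitriou [11] always has a solution.

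**Definition 1 (SMITH).** Given a graph in which all degrees are odd, together with a Hamiltonian cycle, find another Hamiltonian cycle.

SMITH is a motivating example for the class PPA. The usual reductions for Hamiltonicity do not apply to it. They force edges by vertices of degree 2, which are forbidden here, or by gadgets with several traversals, which give away a second cycle.

Our construction resembles the technique that Hoefer and Wagner [8] developed for locally stable matchings. In their reductions, one end of a matching edge is handed along a prescribed track. Other edges are parked so that they encode a truth assignment, and they decide which way the travelling edge can take through a branching. Local gadgets without a stable state exclude the unwanted outcomes.

In our reduction, the free end of a Hamiltonian path plays the role of the travelling edge, and short cycles exclude the unwanted outcomes. The new difficulty is that the travelling end may never get stuck, because every dead end would be a spurious solution.

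### 1.1 Results and Contribution

Our main result is that **SMITH is PPA-complete, even for graphs in which every degree is 3 or 5** (Theorem 3). A polynomial-time algorithm for SMITH would therefore solve every problem in PPAD, and it would yield a randomized polynomial-time algorithm for factoring [9].

In Section 3 we reduce a PPA-complete problem to *flip systems*, in which a move changes one Boolean variable. In Section 4 we realize a flip system by the Hamiltonian paths of a graph. In Section 5 we close these paths into cycles and make all degrees odd.

Some authors reserve the name SMITH for cubic graphs. We do not settle that case. Proposition 4 shows that our vertices of degree 5 cannot simply be replaced by cubic gadgets.

### 1.2 Related Work

Thomason's proof gives an algorithm based on path rotations, an operation also used by Pósa [12]. Krawczyk [10] and Cameron [5] showed that this algorithm can take exponential time. Their bounds concern one algorithm, and we are not aware of an earlier hardness result for the problem itself. On the positive side, there are faster exponential algorithms for cubic graphs [6] and efficient algorithms for bipartite Pfaffian graphs [4].

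Known PPA-complete problems include circuit versions of the Chevalley–Warning theorem [2], as well as consensus halving and necklace splitting [7]. SMITH adds a problem whose input is just a graph and a cycle.

We borrow several standard ideas. The schedule in Theorem 1 follows Bennett's reversible computation [3]. The guards in Proposition 1 are a form of inclusion–exclusion modulo 2. The separating set in Theorem 3 is in the spirit of Thomassen [14], and Proposition 4 adapts the colouring proof of Smith's theorem [15].

## 2 Preliminaries

All graphs are simple. PPA consists of the search problems that reduce to the following one: given a circuit describing a graph of maximum degree 2, and a leaf, find another leaf. We use two known results.

- SMITH is in PPA [11].
- The following problem LONELY is PPA-complete [1]. We are given a circuit $C:\{0,1\}^n\to\{0,1\}^n$. Two distinct nonzero strings $y,y'$ are *partners* if $C(y)=y'$ and $C(y')=y$. The task is to find a nonzero string without a partner.

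Let $\sigma(y)$ be the partner of $y$, or $y$ itself if there is none. Then $\sigma$ is an involution computed by a small circuit, $\sigma(0)=0$, and LONELY asks for another fixed point.

We write $\overline Y$ for the reverse of a path $Y$. Let $X\,u\,Y$ be a Hamiltonian path whose last vertex has an unused edge to $u$. Adding this edge and deleting the edge after $u$ gives the Hamiltonian path $X\,u\,\overline Y$. This is the *rotation at $u$*. Deleting the edge before $u$ instead would leave a cycle.

## 3 Flip Systems

### 3.1 Complexity

We consider assignments to a set of Boolean variables that includes two special variables $\alpha$ and $\beta$. There are three *doors* $a,b_0,b_1$. Door $a$ is *open* if $\alpha=0$. Door $b_j$ is open if $\alpha=1$ or $\beta=j$. Thus exactly two doors are open under every assignment.

**Definition 2 (Flip System).** A flip system consists of a CNF formula $\Phi$ and a decision tree for each door. No branch queries a variable twice. Each leaf is labelled *halt* or *flip $\xi$* for a variable $\xi$. Every leaf *flip $\xi$* must meet two conditions.

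- **(F1)** The variable $\xi$ is not queried on the way to the leaf. If a satisfying assignment reaches the leaf, it still satisfies $\Phi$ after flipping $\xi$.
- **(F2)** If $\xi\in\{\alpha,\beta\}$, the door of the tree is open under every satisfying assignment that reaches the leaf.

A *stop* is a satisfying assignment together with an open door whose tree takes the assignment to a halting leaf.

By (F1), the door in (F2) is open for both values of $\xi$. So $\alpha$ is flipped only behind door $b_\beta$. The variable $\beta$ is flipped either behind $a$ with $\alpha=0$, or behind some $b_j$ with $\alpha=1$.

Intuitively, the satisfying assignments form paths and cycles, and the stops are the ends of the paths. With only two doors, the parity of the assignment would orient these paths and the problem would lie in PPAD. This is why there are three.

**Theorem 1.** *Given $\sigma$, one can construct in polynomial time a flip system whose stops are in bijection with the fixed points of $\sigma$. The bijection is computable in polynomial time in both directions.*

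*Proof.* Let $\sigma_0$ flip the last bit of a string, and let $\sigma_1=\sigma$. For $i\in\{0,1\}$ put $\mathrm{rep}_i(y)=\min\{y,\sigma_i(y)\}$. Let $\mathrm{sel}_i(y)$ be 0 if $y=\mathrm{rep}_i(y)$ and 1 otherwise. The system will convert between these two encodings of $y$ and change the selector at either end of the conversion.

Let $K_i$ be a circuit of fan-in 2 that, on input $u$, tests whether $u\le\sigma_i(u)$ and whether $u=\sigma_i(u)$. It also computes $\mathrm{rep}_{1-i}$ and $\mathrm{sel}_{1-i}$ of both $u$ and $\sigma_i(u)$. We pad the circuits so that their total number $M\ge 3$ of inputs and gates is odd.

A *cell* $Z$ is a pair of variables $Z^0,Z^1$. It is *empty* if both are 0 and *full* otherwise. It *holds $j$* if only $Z^j$ is 1. We use one cell for every input and gate, and three further cells $E_0,E_1,S$. We set $\beta=S^1$. The only variable outside the cells is $\alpha$.

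*Assignments.* Let $T=M+6$. For each string $y$ we define assignments $x(y,0),\dots,x(y,T)$, all with $\alpha=0$. In $x(y,0)$, the cells of $K_0$ hold its computation on $\mathrm{rep}_0(y)$, the cell $S$ holds $\mathrm{sel}_0(y)$, and all other cells are empty. Step $\tau$ leads from $x(y,\tau-1)$ to $x(y,\tau)$.

| Step | Action |
|---|---|
| $1$ | write $\mathrm{sel}_1(y)$ into $E_1$ |
| $2$ | write $\mathrm{sel}_0(y)$ into $E_0$ |
| $3$ | erase $S$ |
| $4,\dots,M+3$ | write the computation of $K_1$ on $\mathrm{rep}_1(y)$ in topological order, then erase the cells of $K_0$ in reverse topological order |
| $M+4$ | write $\mathrm{sel}_1(y)$ into $S$ |
| $M+5$ | erase $E_0$ |
| $M+6$ | erase $E_1$ |

Each step flips one variable of one cell. Which of the two it flips is determined by at most three other full cells: the predecessors of a gate, a copy of a selector, or a selector and two outputs of a completely filled circuit. No cell is changed by both an odd and an even step.

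For each $i$ and each $u<\sigma_i(u)$ we add three *turning assignments*. They have $\alpha=1$ and $(S^0,S^1)\in\{(1,0),(1,1),(0,1)\}$. The cells of $K_i$ hold the computation on $u$, and all remaining cells are empty. We assign them time 0 if $i=0$ and time $T$ if $i=1$.

*The formula.* We describe this set of assignments by polynomially many constraints of constant arity, which we then write in CNF. Each of the steps $4,\dots,M+3$ has its own cell, which shows whether the step is done. We require the following.

- No cell other than $S$ has both variables equal to 1.
- For $4\le\tau<M+3$, step $\tau+1$ is done only if step $\tau$ is done.
- The values of $\alpha,S^0,S^1$, together with the fullness of $E_0$, $E_1$ and the cells of steps 4 and $M+3$, form one of the combinations allowed above.

The pattern of full cells is now that of a unique time $\tau$, and each given time can be recognized from a constant number of cells.

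For each $\tau$, choose a circuit $K_i$ that is completely filled at that time, and let $u$ be its input. Conditional on time $\tau$, we require that its gates are correct and that $u\le\sigma_i(u)$. If $\alpha=1$, we require $u\ne\sigma_i(u)$.

If $\alpha=0$, let $j$ be the content of $E_i$, or that of $S$ if $E_i$ is empty. We require $j=0$ when $u=\sigma_i(u)$. Then $(u,j)$ encodes a unique string $y$, and we require every other full cell to hold its value in $x(y,\tau)$. As before, each such value is determined by a constant number of cells. This completes $\Phi$.

*The tree of $a$.* It queries $\alpha$ and halts if $\alpha=1$. Any other satisfying assignment directly precedes or follows exactly one odd step. The tree finds this step by querying $E_0$ and by a binary search on the cells of the even steps among $4,\dots,M+3$. It then queries the cells that determine the variable of the step, and flips that variable.

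*The tree of $b_j$.* It queries $E_1$. If $E_1$ is full, a satisfying assignment directly precedes or follows exactly one even step. The tree finds this step from $S$ and the cells of the odd steps among $5,\dots,M+2$, and it proceeds as before.

If $E_1$ is empty, the time is 0 or $T$. The tree queries the cell of $K_1$ that tests $u=\sigma(u)$, and it halts if this cell holds 1. Otherwise it queries $S^{1-j}$.

- If $S^{1-j}=0$, it flips $\alpha$.
- If $S^{1-j}=1$, it queries $\alpha$. It flips $S^j$ if $\alpha=1$ and halts if $\alpha=0$.

In all three trees, branches taken by no satisfying assignment halt. The depth is $O(\log M)$, so the size is polynomial.

*Correctness.* A leaf that belongs to step $\tau$ exchanges $x(y,\tau-1)$ and $x(y,\tau)$ without querying the cell it changes. The steps that change $S$ are odd, so they lie behind $a$ with $\alpha=0$. The remaining flips move $(\alpha,S^0,S^1)$ along
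$$(0,1,0)\overset{b_0}{\longleftrightarrow}(1,1,0)\overset{b_1}{\longleftrightarrow}(1,1,1)\overset{b_0}{\longleftrightarrow}(1,0,1)\overset{b_1}{\longleftrightarrow}(0,0,1).$$
Hence (F1) and (F2) hold.

Suppose a satisfying assignment reaches a halting leaf. Then the door is closed, unless the assignment is $x(y,T)$ with $\sigma(y)=y$. In that case $\alpha=\beta=0$, and there is exactly one stop, at door $b_0$. ∎

### 3.2 Removing the Clauses

Our graph will enforce only constraints on two literals. A *conflict* is a pair of literals on different variables, and it is *violated* if both are true. To get rid of longer clauses, we let every false clause release a variable that can be flipped freely.

A *program* is an acyclic branching program whose sinks are labelled *halt* or *flip $\xi$*.

**Proposition 1.** *Given a flip system, one can construct in polynomial time additional variables, called guards, a set of conflicts, and a program for each door with the following properties.*

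- **(P1)** *No path to a sink "flip $\xi$" queries $\xi$. If $\xi\in\{\alpha,\beta\}$, the door is open under every assignment that reaches the sink.*
- **(P2)** *If an assignment reaches a sink "flip $\xi$" and violates a conflict before or after the flip, then it violates a conflict that does not involve $\xi$.*
- **(P3)** *The pairs of a conflict-free assignment and an open door whose program halts are exactly the stops, with all guards set to 0.*

*Proof.* For a leaf $\lambda$, let $\Phi_\lambda=\Phi$ if $\lambda$ halts. If $\lambda$ flips $\xi$, let $\Phi_\lambda$ be $\Phi$ with 0 substituted for $\xi$. Discard the clauses that are tautologies or are made true by the branch to $\lambda$. By (F1), an assignment that reaches $\lambda$ satisfies $\Phi_\lambda$ if and only if it satisfies $\Phi$.

For each clause $C$ of $\Phi_\lambda$ we introduce a guard $g$. Its *term* is the conjunction of the literals on the branch to $\lambda$ and the negations of the literals of $C$. The term contains no complementary literals, and it is false whenever $\Phi$ is true. For each literal $\ell$ of the term we add the conflict $\{g,\neg\ell\}$.

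We replace $\lambda$ by a program that tests the clauses of $\Phi_\lambda$ in turn. At the first false clause it flips the guard of that clause. If all clauses are true, it ends in a sink with the label of $\lambda$.

Only assignments that satisfy $\Phi$ reach this last sink, which gives (P1). Such an assignment makes all terms false, so it is conflict-free exactly when all guards are 0. This gives (P3).

For (P2), suppose first that $\xi$ is a guard. Its term is true, so no conflict involving $\xi$ is violated for either value of $\xi$.

Now let $\xi$ be an original variable. Then $\Phi$ holds before and after the flip. A violated conflict contains a guard $g$ of value 1, and the term of $g$ is false for both values of $\xi$. So the term has a false literal $\ell$ on another variable, and $\{g,\neg\ell\}$ is violated. ∎

## 4 Hamiltonian Paths

We now build a graph $H$ with a vertex $s$ of degree 1. Throughout this section, Hamiltonian paths start at $s$.

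### 4.1 Gadgets

A *rod* between two vertices is a path of length 2 through a new vertex. Apart from $s$ and the middles of the rods, $H$ consists of *plugs* and *sockets*.

A plug is a vertex with one rod, an edge to its *home* socket, and at most one further edge, which leads to its *target* socket. Edges between plugs and sockets are *track edges*. There are three kinds of socket.

- A *simple socket* is a vertex with one rod. Its *capacity* is 1.
- A *switch* is a vertex with three track edges and no rod. Its capacity is 2.
- The *ring* is a single 7-cycle, described below. Its capacity is 1.

A *joint* $c$ consists of a simple socket $c^-$ and a plug $c^+$ whose home is $c^-$. We describe gadgets by *words*, in which consecutive pieces are connected by rods. The piece $c$ stands for $c^-c^+$, and $\overline c$ stands for $c^+c^-$. An arrow leads from a plug to its target.

**Example (Bracket).** A bracket for a variable $\xi$ consists of three joints $p,q,r$ with $p^+\to q^-$ and $q^+\to r^-$. It occupies two places in a word. The symbol $\langle_\xi$ stands for $r\,p$, and the symbol $\rangle_\xi$ stands for $\overline q$. The *terminals* $1,2,3,4$ of the bracket are $r^-,p^+,q^+,q^-$.

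The value $\xi=0$ will mean that the three plugs use their home edges. The bracket then joins 1 to 2 and 3 to 4. The value $\xi=1$ will mean that they use their target edges. The bracket then joins 1 to 3 and 2 to 4.

The bracket is *ready* on a Hamiltonian path if its plugs are at home and the terminals appear in the order $1,2,3,4$. If this path ends in a plug with target $p^-$, the rotations at $p^-,q^-,r^-$ give
$$X\,r\,p\,N\,\overline q\,Y\;\to\;X\,r\,p^-\,\overline Y\,q\,\overline N\,p^+\;\to\;X\,r\,p^-\,\overline Y\,q^-p^+N\,q^+\;\to\;X\,r^-q^+\,\overline N\,p^+q^-\,Y\,p^-r^+. \tag{1}$$
Thus the middle part $N$ is reversed, while $X$ and $Y$ keep their order and direction. The path now ends in $r^+$.

A bracket for $\neg\xi$ is obtained by exchanging the rods at terminals 2 and 3. For any literal,- if it is false, both symbols are crossed straight through;
- if it is true, the left sides of the two symbols are joined to each other, and so are the right sides. ∎

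The *main word* consists of $s$, followed in any order by gadgets of the following kinds.

| Gadget | Word | Targets |
|---|---|---|
| relay | $c\;o$ | $o^+\to c^-$ |
| query of $\xi$ | $c_0\;c_1\;o\;\langle_\xi\;(d_0\,m\,d_1)\;\rangle_\xi$ | $o^+\to m$, $\ d_j\to c_j^-$ |
| variable $\xi$ | $c\;\overline w\;o$ | $o^+\to c^-$, $\ c^+\to w^-$ |
| conflict $\{\ell,\ell'\}$ | $\langle_\ell\;\langle_{\ell'}\;\rangle_\ell\;\rangle_{\ell'}$ | |

The piece $(d_0\,m\,d_1)$ is a switch $m$ that is the home of two plugs $d_0,d_1$. The socket $o^-$ is the *entrance* of its gadget. There is one gadget for each variable and each conflict. We also include a word $\langle_\xi\,\rangle_\xi$ for each $\xi$, so that every variable has a bracket.

If at most one of $\ell,\ell'$ is true, the conflict gadget forms a single path from its left end to its right end. If both are true, its first and third inner rods lie on a cycle.

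**Example (Centre).** The centre follows the main word. It contains a switch $z$ that is the home of three plugs $a,b_0,b_1$, one for each door. It also contains two brackets $A,A'$ for $\alpha$, a bracket $B$ for $\beta$, and the ring $v_0v_1\cdots v_6v_0$.

The ring has two track edges. It is the home of a plug $f$ through the edge $fv_6$. It is the target of a plug $e$, specified below, through the edge $ev_0$.

We write $A_i$ for terminal $i$ of $A$, and similarly for the other brackets. One rod connects the end of the main word to $A'_1$. The other rods are
$$A'_2v_2,\quad A'_3v_3,\quad A'_4v_5,\quad v_4B_1,\quad B_2A_1,\quad B_3A_3,\quad B_4v_1,\quad A_2b_1,\quad A_4b_0,\quad fa.$$
The ring has two positions.

- *At rest*, it is covered by the paths $fv_6v_0v_1$, $v_2v_3$ and $v_4v_5$.
- When *turned*, it is covered by $ev_0v_6v_5$, $v_1v_2$ and $v_3v_4$.

With the ring at rest, $A'_1$ is joined to $B_1$, and $B_4$ is joined to $a$. The centre without $z$ then consists of two paths.

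| Values | First path | Second path |
|---|---|---|
| $\alpha=0,\ \beta=0$ | $A'_1\cdots B_1B_2A_1A_2\,b_1$ | $b_0\,A_4A_3B_3B_4\cdots a$ |
| $\alpha=0,\ \beta=1$ | $A'_1\cdots B_1B_3A_3A_4\,b_0$ | $b_1\,A_2A_1B_2B_4\cdots a$ |
| $\alpha=1$ | $A'_1\cdots B_1\cdots B_4\cdots a$ | $b_1\,A_2A_4\,b_0$ |

In every case the first path ends at the closed door, and the second joins the two open doors. ∎

It remains to assign the other targets.

*Loops.* For each variable we order its brackets, with $A$ before $A'$. The plug $w^+$ of the variable targets $p^-$ of the first bracket. Each $r^+$ targets $p^-$ of the next bracket, and the last one targets $w^-$. We call this cycle of joints the *loop* of the variable.

*Programs.* Every inner node of a program gets a query gadget, and every sink gets a relay. Each door plug targets the entrance of the root of its program. The plug $c_j^+$ of a query targets the entrance of the successor for answer $j$. The plug $c^+$ of a halting sink has no target. The plug $c^+$ of a sink *flip $\xi$* targets the entrance of the gadget of $\xi$.

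There is one exception. The sinks *flip $\alpha$* behind door $b_1$ lead to a common relay. The plug $c^+$ of this relay is $e$, and $f$ targets the entrance of the gadget of $\alpha$. The reason is that, behind $b_1$, the terminals of $A$ appear in the order $3,4,1,2$. Turning the ring will make $A$ ready.

Finally, if more than two plugs would target one entrance, we merge them through a binary tree of relays. The resulting graph $H$ has polynomial size and maximum degree at most 4.

### 4.2 States

A *state* designates one plug as the *head* and attaches every other plug to its home or its target, so that all sockets are filled exactly to capacity. We identify the state with the spanning subgraph formed by all rods, the chosen track edges, and the corresponding position of the ring. In this subgraph $s$ and the head have degree 1, and all other vertices have degree 2. So a state either is a Hamiltonian path or contains a cycle.

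States have a simple structure. Exactly one door plug is not at home. At every socket other than $z$, the number of visiting plugs equals the number of its own plugs that are not at home, and this number is at most 1. Following the displaced plugs from the door, we therefore obtain a path of targets that ends at the head. We call it the *route*. All other displaced plugs form cycles of targets, and the only such cycles are the loops.

A state is *outer* if its route does not enter a loop. An outer state defines an assignment, in which $\xi=1$ if and only if the plugs of its loop are displaced. In that case the loop joins $w^+$ to $w^-$ by a path through the rods $p^-r^+$ of its brackets. This path takes the place of the edge $w^+w^-$ in the variable gadget.

An outer state is *good* if its assignment violates no conflict, its door is open, and its route leaves each query switch it passes through the plug $d_j$ of the correct answer.

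**Proposition 2.** *An outer state is a Hamiltonian path if and only if it is good.*

*Proof.* Suppose the state is not good. If a query has correct answer $j$ but is left through $d_{1-j}$, then $m$ is attached to both $o^+$ and $d_j$. The bracket joins these two plugs, so there is a cycle. A violated conflict also gives a cycle.

In the remaining case all answers are correct and the door is closed. By (P1), the route does not reach a sink *flip $\alpha$*, so the ring is at rest. The two open doors are attached to $z$ and close a cycle.

Now suppose the state is good. We fix the assignment and extend the route one plug at a time. When the door plug is the head, the state is a Hamiltonian path that runs through the main word from left to right and then through the centre.

A relay or a variable gadget has the form $c\,N\,o$. The rotations at $o^-$ and $c^-$ give
$$X\,c\,N\,o\,Y\;\to\;X\,c\,N\,o^-\,\overline Y\,o^+\;\to\;X\,c^-o^+\,Y\,o^-\,\overline N\,c^+. \tag{2}$$
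In a query with correct answer $j$, the path meets $d_j,m,d_{1-j}$ in this order. The rotation at $o^-$ reverses this order, so the rotation at $m$ makes $d_j$ the head. The rotation at $c_j^-$ then restores the direction of everything after the gadget.

In each case a part of the gadget is appended to the end of the path, and everything outside the gadget keeps its order and direction. The route visits no gadget twice, so the argument can be repeated.

It remains to pass from head $e$ to head $f$. By (P1), the door is $b_1$ and $\beta=1$. The Hamiltonian path with head $e$ covers the vertices outside the ring by four paths. Counting the edges $ev_0$ and $fv_6$, these paths make the following connections:
$$\begin{aligned}
\alpha=0:&\qquad s\sim v_2,\quad v_3\sim v_5,\quad v_4\sim v_6,\quad v_1\sim v_0,\\
\alpha=1:&\qquad s\sim v_3,\quad v_2\sim v_5,\quad v_4\sim v_1,\quad v_6\sim v_0.
\end{aligned} \tag{3}$$
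Turning the ring gives
$$s\sim v_2v_1\sim v_0v_6v_5\sim v_3v_4\sim f\qquad\text{or}\qquad s\sim v_3v_4\sim v_1v_2\sim v_5v_6v_0\sim f,$$
respectively. Both are Hamiltonian paths, and the part before the centre is unchanged. ∎

A *step* at a simple socket attaches the head to that socket and makes the plug that was there the new head. The next proposition says that the head never runs into a dead end at such a socket.

**Proposition 3.** *If two states differ by a step at a simple socket, then both or neither are Hamiltonian paths.*

*Proof.* A step between outer states changes neither the assignment, nor the door, nor any answer on the route. So Proposition 2 applies.

Every other step belongs to a sequence that changes one variable $\xi$. This sequence begins in an outer state with $\xi=0$ whose head is the plug $c^+$ of the gadget of $\xi$. The head travels once around the loop. The sequence ends in the outer state with the same route and $\xi=1$. We show that all or none of its states are Hamiltonian paths.

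Suppose the route contains a wrong answer. By (P1), this query does not concern $\xi$, so its cycle persists throughout the sequence. Otherwise, the assignment reaches a sink *flip $\xi$*.

If a conflict is violated at either end of the sequence, (P2) gives a cycle that persists. If the door is closed at either end, then $\xi\notin\{\alpha,\beta\}$ by (P1), and the cycle through $z$ persists.

In the remaining case both ends are good. By (2), the first state ends in $w^-w^+c^+$, so the rotation at $w^-$ makes $w^+$ the head. By (1), it now suffices to show that each bracket of $\xi$ is ready when its turn comes.

No query of $\xi$ has been visited, so the brackets in queries are ready. So is the extra word $\langle_\xi\,\rangle_\xi$. In a conflict involving $\xi$ the other literal is false, because both ends of the sequence are good. These brackets are ready as well. Applying (1) to any of these brackets leaves the other gadgets and the centre as they were.

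For the centre there are three cases.

- Let $\xi=\beta$. Behind door $a$ we have $\alpha=0$, and the path contains $B_1B_2A_1A_2\,b_1zb_0\,A_4A_3B_3B_4$. Behind a door $b_j$ we have $\alpha=1$, and it contains $B_1B_2A_1A_3B_3B_4$. So $B$ is ready.

- Let $\xi=\alpha$ behind door $b_0$. Then $\beta=0$, and the path reads
$$A'_1A'_2\,v_2v_3\,A'_3A'_4\,v_5v_4\,B_1B_2\,A_1A_2\,b_1\,z\,a\,f\,v_6v_0v_1\,B_4B_3\,A_3A_4\,b_0.$$
So $A$ is ready, and $A'$ is still ready after $A$ has been changed.

- Let $\xi=\alpha$ behind door $b_1$. Then $\beta=1$ and the ring is turned. The path reads
$$A'_1A'_2\,v_2v_1\,B_4B_2\,A_1A_2\,b_1\cdots e\,v_0v_6v_5\,A'_4A'_3\,v_3v_4\,B_1B_3\,A_3A_4\,b_0\,z\,a\,f.$$
So $A$ is ready. Changing it reverses the part from $A_2$ to $A_3$, after which $A'$ is ready. ∎

### 4.3 Ends of Even Degree

**Theorem 2.** *The Hamiltonian paths of $H$ from $s$ to a vertex of even degree are in bijection with the stops of the flip system. The bijection is computable in polynomial time in both directions.*

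*Proof.* Let $P$ be a Hamiltonian path from $s$ to $t$. It contains every rod, except that one edge is missing if $t$ is the middle of a rod. In that case we say that the rod is *broken at* the other end of the missing edge.

Let $\nu$ be the number of plugs. Every socket is the home of as many plugs as its capacity, except that $z$ has one more. The total capacity is therefore $\nu-1$.

Call a plug or socket *exceptional* if it contains $t$ or has a rod broken at it. Exactly one of them is exceptional. Every other plug uses one track edge of $P$, and every other socket uses as many as its capacity. For the ring this holds by parity: if it is not exceptional, then $P$ uses an even number of the seven edges leaving it, including all five rod edges.

We count the track edges of $P$ once at the plugs and once at the sockets. An exceptional plug must use no track edge, and an exceptional socket must exceed its capacity by one. This leaves three cases.

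*Case 1: a simple socket $u$ has a broken rod and uses two track edges.* Add the missing edge $tu$. Deleting the track edge after $u$ gives a state that is a Hamiltonian path. Deleting the track edge before $u$ gives a state with a cycle. These states differ by a step at $u$, which contradicts Proposition 3.

*Case 2: the ring uses both of its track edges.* If $t$ lies on the ring, it has degree 3. Otherwise a rod is broken at some $v_i$ with $1\le i\le5$. Then $P$ covers the ring by
$$v_{i-1}v_iv_{i+1},\qquad v_{i+2}v_{i+3},\qquad v_{i+4}v_{i+5},$$
with indices modulo 7.

Outside the ring, $P$ agrees with an outer state with head $e$. This state has no wrong answer and no violated conflict, since the resulting cycle would lie in $P$. By (P1) it is good, so the outside connections are those of (3), with the one at $v_i$ ending in $t$. Every possibility fails:

| $i$ | $\alpha=0$ | $\alpha=1$ |
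|---|---|---|
| 1 | cycle $v_3v_4\sim v_6v_5\sim v_3$ | cycle $v_0v_1v_2\sim v_5v_6\sim v_0$ |
| 2 | $P$ ends before it reaches the ring | cycle $v_6v_0\sim v_6$ |
| 3 | cycle $v_0v_1\sim v_0$ | $P$ ends before it reaches the ring |
| 4 | cycle $v_3v_4v_5\sim v_3$ | cycle $v_6v_0\sim v_6$ |
| 5 | cycle $v_4v_5v_6\sim v_4$ | cycle $v_4v_5v_6\sim v_0v_1\sim v_4$ |

*Case 3: $t$ is a plug.* Then $P$ is a state with head $t$. A plug has even degree only if it has no target, that is, only if it is the plug $c^+$ of a halting sink.

By Proposition 2, the paths in question are exactly the good outer states with such a head. Each is determined by its assignment and its door, and by (P3) these pairs are the stops. ∎

## 5 Hamiltonian Cycles

### 5.1 Degrees Three and Five

**Theorem 3.** *SMITH is PPA-complete, even for graphs in which every degree is 3 or 5.*

*Proof.* Membership is known, and we reduce from LONELY. By Theorems 1 and 2, the fixed point 0 gives a Hamiltonian path $P_0$ of $H$ from $s$ to a vertex $t_0$ of degree 2. Let $W$ be the set of vertices of even degree in $H$. Any other Hamiltonian path from $s$ to $W$ yields a nonzero fixed point of $\sigma$.

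Put $k=|W|+3\ge5$. The graph $G$ consists of two copies $H',H''$ of $H$, *hubs* $h_1,\dots,h_k$, and vertices $u_2,\dots,u_{k-1}$. We add the following edges.

- Each $u_i$ is joined to $h_{i-1}$, $h_i$ and $h_{i+1}$.
- The vertex $s'$ is joined to $h_1$ and $h_2$, and $t_0'$ is joined to $h_2$.
- The vertex $s''$ is joined to $h_1$ and $h_k$, and $t_0''$ is joined to $h_k$.
- Each vertex of $W\setminus\{t_0\}$ receives its own hub among $h_3,\dots,h_{k-2}$, and both of its copies are joined to that hub.
- The hub $h_2$ is joined to $h_{k-1}$.

The hubs $h_1,h_{k-1},h_k$ have degree 3, and the other hubs have degree 5. All remaining vertices have degree 3 or 5. We supply the Hamiltonian cycle
$$C_0=h_1\,P_0'\,h_2\,u_2\,h_3\,u_3\cdots u_{k-1}\,h_k\,\overline{P_0''}\,h_1.$$

Let $C$ be any Hamiltonian cycle of $G$. Deleting the $k$ hubs from $G$ leaves $k$ components. Hence $C$ uses no edge between hubs and crosses each component in a single path. Since $s$ has degree 1 in $H$, each copy of $H$ is crossed by a Hamiltonian path with one end at $s$. Its other end is adjacent to a hub, so it lies in $W$.

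Suppose both paths are copies of $P_0$. Then the edges $s'h_2$ and $s''h_k$ would close shorter cycles, so $C$ uses $s'h_1$ and $s''h_1$. This saturates $h_1$, so $u_2$ must use $h_2$ and $h_3$. This saturates $h_2$, so $u_3$ must use $h_3$ and $h_4$. Continuing in this way gives $C=C_0$.

Every other Hamiltonian cycle therefore contains a copy of a Hamiltonian path from $s$ to $W$ that differs from $P_0$. This path solves the instance of LONELY. ∎

**Remark.** The same instances remain hard if the second cycle must contain a prescribed edge of $C_0$, since every second cycle yields a solution.

### 5.2 Cubic Graphs

To obtain a cubic graph, one might replace each vertex of degree 5 by a cubic gadget with five dangling edges. Such a gadget should admit only traversals in one piece, and the traversal used by $C_0$ should be unique. These two requirements are incompatible.

**Proposition 4.** *Let $Z$ be a cubic graph with five dangling edges. Suppose the number of Hamiltonian paths of $Z$ between the first two dangling edges is odd. Then $Z$ can be covered by two disjoint paths that end in four of the dangling edges.*

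*Proof.* Fix colours from $\{1,2,3\}$ on the dangling edges, and count the extensions to proper edge colourings. The edges of colours 1 and 2 form a spanning system of paths and even cycles. A system with $c$ cycles arises from either 0 or $2^c$ extensions.

The graph $Z$ has an odd number of vertices. So every Hamiltonian path between the first two dangling edges is compatible with the colours $(1,2,3,3,3)$, and these colours have an odd number of extensions. Exchanging colours 2 and 3 shows the same for $(1,3,2,2,2)$. One of the corresponding systems must have no cycle, and it consists of the two required paths. ∎

## 6 Conclusion

We have shown that finding a second Hamiltonian cycle in a graph with odd degrees is as hard as any problem whose solution is guaranteed by the parity argument. Degrees 3 and 5 suffice.

The main open problem is the cubic case. By Proposition 4, a hardness proof will need more than a vertex-by-vertex simulation of our instances. It would also be interesting to determine the complexity of SMITH for planar graphs and for bipartite graphs.
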